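\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Imag}{\operatorname{Im}}

\begin{document}
\title[Blow-up for Schr\"odinger maps]{Finite-time blow-up for Schr\"odinger maps\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $d\geqslant3$ we construct a Schr\"odinger map from $\RR^d$ into a compact K\"ahler manifold which starts from smooth data, constant outside a compact set, and becomes singular in finite time. For even $d$ the target can be taken to be a complex projective space. The proof combines a geometric energy estimate for covariant time derivatives with a topological argument.
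\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the breakdown of smooth solutions to the Schr\"odinger map equation. Let $N$ be a compact K\"ahler manifold with complex structure $J$ and Levi-Civita connection $\nabla$. We consider
\begin{alignat}{2}
u_t&=J_u\sum_{j=1}^d\nabla_j\p_ju&\quad\text{in}\quad&(0,T)\times\RR^d,\label{pde}\\
u(0,x)&=u_0(x)&\quad\text{in}\quad&\RR^d,\label{data}
\end{alignat}
for an $N$-valued function $u(t,x)$. When $N=\mathbb S^2$, this is the continuum Heisenberg model of ferromagnetism. The energy $\int|\nabla u|^2dx$ is conserved. With respect to the scaling $u(\rho^2t,\rho x)$ it is subcritical for $d=1$, critical for $d=2$ and supercritical for $d\geqslant3$.

We recall what is known. Local existence was proved by Sulem, Sulem and Bardos \cite{SSB} for $\mathbb S^2$, and by Ding and Wang \cite{DW} and McGahagan \cite{Mc} for K\"ahler targets. See \cite{TZ} for recent work at low regularity. The question whether these solutions persist goes back at least to Ding's survey \cite{Ding}. They do when $d=1$ \cite{RRS,WZ}, and when the data are small in the critical Sobolev space \cite{BIKT,Li}. For $d=2$ and $N=\mathbb S^2$, finite-time blow-up was established by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{P}. Further rates are obtained in \cite{JXYZ}.

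For $d\geqslant3$, the closest result is due to Ding, Tang and Zeng \cite{DTZ}, who found equivariant self-similar solutions from $\CC^n$ into $\CP^n$. See also \cite{GSZ}. Such solutions lie outside the Sobolev class of the local theory, where their energy would be both conserved and proportional to $(T-t)^{(d-2)/2}$. Two-dimensional solutions extended trivially to $\RR^d$ have infinite energy as well. Since \eqref{pde} has infinite speed of propagation, one cannot simply cut these examples off. To our knowledge it has remained open whether a solution in the Sobolev class can blow up on $\RR^d$ for any $d\geqslant3$ and any compact K\"ahler target.

Our purpose is to show that this happens in every dimension $d\geqslant3$. We use the following targets. Here $g_{FS}$ is the Fubini--Study metric of holomorphic sectional curvature $4$.

\begin{definition}\label{targets}
Let $d\geqslant3$.

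(a) If $d=2n$, identify $\RR^d$ with $\CC^n$ and let $N=(\CP^n,g_{FS})$.

(b) For any $d$, let $N\subset\CP^d\times\CP^{d+1}$ be the closure of the graph of
$$[\xi_0:\xi]\mapsto[\xi_0^2:\sqrt2\,\xi_0\xi:\xi\cdot\xi],\qquad \xi\in\CC^d,\quad\xi\cdot\xi=\textstyle\sum_j\xi_j^2,$$
with the metric induced by $\frac{d-2}{d-1}g_{FS}\oplus\frac1{2(d-1)}g_{FS}$.
\end{definition}

In case (b) the components of the map generate the ideal sheaf of the smooth quadric $\{\xi_0=\xi\cdot\xi=0\}$. So $N$ is the blow-up of $\CP^d$ along this quadric, and it is a compact K\"ahler manifold. We write points off the exceptional divisor as $[\xi_0:\xi]$.

\begin{theorem}\label{main}
Let $d\geqslant3$, let $N$ be as in Definition~\ref{targets}, and let $\eta>0$. There is a smooth map $u_0:\RR^d\to N$, constant for $|x|\geqslant\eta$ and of energy less than $\eta$, such that the maximal solution of \eqref{pde}-\eqref{data} has a finite lifespan $T$. Moreover, for some $C>0$,
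$$\frac{1}{C(T-t)}\leqslant\|\nabla u(t)\|_{L^\infty}\leqslant\frac{C}{T-t},\qquad0\leqslant t<T.$$
\end{theorem}

\begin{theorem}\label{profile}
The solution in Theorem~\ref{main} can be chosen so that $|\nabla u(t,x)|\leqslant C(1+|x|^{-1})$ and, for some $\mu\in\CC\setminus\{0\}$,
$$u\bigl(t,(T-t)x\bigr)\longrightarrow[1:\mu x]\qquad\text{as }t\uparrow T,$$
locally uniformly in $x\in\RR^d$.
\end{theorem}

Thus a harmonic map concentrates at a single point, faster than the self-similar rate $(T-t)^{1/2}$. In case (a) this harmonic map is the standard embedding $\CC^n\subset\CP^n$. We do not treat the target $\mathbb S^2$, and we make no claim about stability.

The mechanism is simple. Write $u=[g(t,|x|):x]$. Constant functions $g$ give stationary solutions, concentrated at the scale $|g|$. Where $|g|\ll|x|$, the function $g$ almost solves the radial free Schr\"odinger equation in dimension $d-2$. A solution of that linear equation can vanish at the origin at some time. We have to show that the nonlinear solution follows it all the way.

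Our tool is the geometric energy method which Onodera \cite{O} used for a third-order flow of closed curves. In that method one differentiates covariantly, cancels the terms that lose derivatives by means of $\nabla J=0$ and the structure of the curvature tensor, and corrects the energy by curvature terms. No smoothing effect is needed. We apply it to $\nabla_t^ku_t$ with $k$ large. A time derivative of the concentrating profile costs only $(T-t)^{-1}$, whereas two space derivatives cost $(T-t)^{-2}$, and so most commutators are negligible. Of the remaining ones, only one has a coefficient growing with $k$, and its main part has a favourable sign.

Several other ideas are borrowed. The first-order factorization of the equation is used for $d=2$ in \cite{GKT,MRR}. The good sign of the conjugate operator during concentration comes from work on wave maps \cite{RS,RR}. Concentration of a stationary solution at a rate set by an outer linear problem goes back to \cite{HV}, and appears for the supercritical NLS in \cite{MRR2}. Many derivatives are used to beat fixed losses in \cite{MRRS}. The data are selected by a standard topological argument, as in \cite{CMM}.

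In Section~\ref{s2} we reduce \eqref{pde} to a first-order system. Section~\ref{s3} introduces the data and the bootstrap hypotheses. Section~\ref{s4} compares the solution with a linear one, and Section~\ref{s5} contains the energy estimate. Both theorems are proved in Section~\ref{s6}.

\section{Geometric Preliminaries}\label{s2}
Embed $N$ isometrically in a Euclidean space and put $y_0=[1:0]$. By a solution we mean a map such that $u-y_0$ is smooth in $t$ with values in every $H^l(\RR^d)$. The group $U(n)$ in case (a), and $O(d)$ in case (b), acts on $\RR^d$ and, through $\xi$, on $N$ by holomorphic isometries. A map commuting with these actions is called equivariant.

We quote the following from \cite{DW,Mc}. If $u_0$ is smooth and equals $y_0$ outside a compact set, then \eqref{pde}-\eqref{data} has a unique solution on a maximal interval $[0,T_{\max})$. The existence time from any initial time is bounded below in terms of the $H^{[d/2]+1}$ norm of $\nabla u$ at that time. By uniqueness, equivariance is preserved.

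\begin{lemma}\label{local}
If $\|\nabla u(t)\|_{L^\infty}$ is bounded on $[0,T_{\max})$, then $T_{\max}=\infty$. If equivariant data $u_{0,\nu}$ converge to $u_0$ in every $H^l$, then on each $[0,t_1]\subset[0,T_{\max})$ the solutions $u_\nu$ exist for large $\nu$ and converge locally smoothly to $u$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{local}]
Since $\nabla J=0$, the difference $\nabla_t\nabla^l\nabla u-J\sum_j\nabla_j^2\nabla^l\nabla u$ is a sum of contractions of $J$ and $\nabla^pR$ with $\nabla^{l_1}\nabla u,\dots,\nabla^{l_{p+3}}\nabla u$, where $R$ is the curvature tensor and $\sum l_i=l-p$. The antisymmetry of $J$ and the Gagliardo--Nirenberg inequality give
$$\frac d{dt}\|\nabla u\|_{H^l}^2\leqslant C(l,\|\nabla u\|_{L^\infty})\|\nabla u\|_{H^l}^2 .$$
This proves the first claim. On an interval where $\|\nabla u_\nu\|_{L^\infty}$ is uniformly bounded, so are all Sobolev norms, and compactness and uniqueness give $u_\nu\to u$ locally smoothly. The functions $|\nabla u_\nu|$ are radial and bounded in $H^1$, so they decay uniformly at infinity. Hence $\|\nabla u_\nu\|_{L^\infty}\to\|\nabla u\|_{L^\infty}$ there, and a continuity argument extends this to $[0,t_1]$.
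\end{proof}

Let $\Sigma=\{[\xi_0:\xi_1e_1]\}\subset N$, with coordinate $v=\xi_1/\xi_0$. It is a component of the fixed set of the reflection which fixes $e_1$ and is $-1$ on the remaining coordinates of $\xi$. So it is a totally geodesic complex curve. In both cases its metric is $|dv|^2/(1+|v|^2)^2$. Put
$$h=\frac{1-|v|^2}{1+|v|^2},\qquad X=v\p_v .$$
Complex numbers act on $T\Sigma$ through $J$, and we write $W\overline{W'}=\langle W,W'\rangle+i\langle W,JW'\rangle$. Then
\begin{equation}\label{sphere}
\begin{gathered}
4|X|^2=1-h^2,\qquad\nabla_WX=hW,\qquad dh(W)=-4\langle X,W\rangle,\\
R(W,W')=4i\Imag(W\overline{W'}).
\end{gathered}
\end{equation}

Our solutions have the form $u=[1:v(r,t)x/r]$, where $r=|x|$, $v(r,t)\in\Sigma$ and $v(0,t)=0$. This form is preserved, because $u(t,re_1)$ stays in the fixed set of the reflection above and $u(t,0)$ is fixed by $-I$. For sections along $v$ we use the inner product $(\Psi,\Phi)=\int_0^\infty\langle\Psi,\Phi\rangle r^{d-1}dr$ and its norm $\|\cdot\|$. Define
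$$V=v_t,\quad q=v_r-\frac Xr,\quad A=\nabla_r-\frac hr,\quad A^*=-\nabla_r-\frac{d-1+h}r .$$
The operator $A^*$ is the formal adjoint of $A$, and both commute with $J$.

\begin{lemma}\label{system}
For such a solution,
\begin{equation}\label{sys}
V=-JA^*q,\qquad\nabla_tq=AV,\qquad AX=hq .
\end{equation}
Moreover $[\nabla_t,A]=B$ and $[\nabla_t,A^*]=\overline B$, where $B$ is the complex function
\begin{equation}\label{B}
B=4V\overline X/r+4i\Imag(V\overline q).
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{system}]
Put $S=|v|^2/(1+|v|^2)=(1-h)/2$. We claim that
\begin{equation}\label{density}
|\nabla u|^2=|v_r|^2+\bigl((d-2)S+|X|^2\bigr)/r^2 .
\end{equation}
In case (a), at the point $re_1$, the direction $ie_1$ contributes $|X|^2/r^2$, and each of the other $d-2$ angular directions contributes $S/r^2$. In case (b), each of the $d-1$ angular directions contributes $S/r^2$ in $\CP^d$ and $2|X|^2/r^2$ in $\CP^{d+1}$. Inserting the weights gives \eqref{density}.

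By symmetry the tension field at $re_1$ is tangent to $\Sigma$. It is therefore determined by the equivariant variations of the energy. From \eqref{density} and \eqref{sphere},
$$V=J\Bigl(\nabla_rv_r+\frac{d-1}rv_r-\frac{d-2+h}{r^2}X\Bigr).$$
Since $\nabla_rq=\nabla_rv_r-hv_r/r+X/r^2$, the right side equals $-JA^*q$. The other two identities in \eqref{sys} follow from $\nabla_tv_r=\nabla_rV$ and $\nabla X=h$. Finally $[\nabla_t,A]=R(V,v_r)-h_t/r$ and $[\nabla_t,A^*]=-R(V,v_r)-h_t/r$, so \eqref{sphere} gives \eqref{B}.
\end{proof}

Write $V_j=\nabla_t^jV$, $q_j=\nabla_t^jq$ and $B_j=\p_t^jB$. The sections $V_j,q_j$ are smooth up to $r=0$, vanish there, and belong to $L^2$ together with their first derivatives. This justifies the integrations by parts below. Differentiating \eqref{sys}, we get
\begin{gather}
V_j=-J(A^*q_j+P_j),\qquad q_{j+1}=AV_j+Q_j,\label{sysj}\\
P_j=\sum_{l=1}^j\binom jl\overline B_{l-1}q_{j-l},\qquad Q_j=\sum_{l=1}^j\binom jlB_{l-1}V_{j-l}.\notag
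\end{gather}

\begin{lemma}\label{ode}
Let $\Psi$ be a section with the properties just listed, and put $H(s,r)=\int_s^rh(\rho)\rho^{-1}d\rho$. Then, for $r,r'>0$,
\begin{gather}
|\Psi(r)|\leqslant r^{2-d}\int_0^rs^{d-2}|A^*\Psi|\,ds,\label{ode1}\\
\|\Psi/r\|+\sup_rr^{d/2-1}|\Psi(r)|\leqslant C(d)\|A^*\Psi\|,\label{hardy}\\
|\Psi(r)|\leqslant e^{H(r',r)}|\Psi(r')|+\Bigl|\int_{r'}^re^{H(s,r)}|A\Psi(s)|\,ds\Bigr|.\label{ode2}
\end{gather}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{ode}]
Since $h\geqslant-1$, we have $\p_r|\Psi|+(d-2)|\Psi|/r\leqslant|A^*\Psi|$. This gives \eqref{ode1}, and the pointwise part of \eqref{hardy} follows by the Cauchy--Schwarz inequality. Integration by parts gives $-(A^*\Psi,\Psi/r)\geqslant\frac{d-2}2\|\Psi/r\|^2$, which is the other part. Inequality \eqref{ode2} is variation of constants.
\end{proof}

We shall also use the chart $w=1/v$, and we set $g=rw$, so that $u=[g:x]$. In this chart
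\begin{equation}\label{chart}
X=-\frac gr\,\p_w,\quad q=\frac{g_r}r\,\p_w,\quad V=\frac{g_t}r\,\p_w,\quad h=\frac{|g|^2-r^2}{|g|^2+r^2}.
\end{equation}
Here $|\p_w|=(1+|w|^2)^{-1}$, and the Christoffel symbol is $-2\overline w/(1+|w|^2)$.

\section{Initial Data and Pointwise Estimates}\label{s3}
We first choose the linear solution. Take a radial $f\in C_0^\infty(\RR^d\setminus\{0\})$ with $f\geqslant0$, $f\neq0$, and put
$$b(t)=i(d-2)(e^{it\Delta}f)(0),\qquad\Xi(t)=\int_0^tb .$$
The kernel of $e^{it\Delta}$ shows that $b(t)\neq0$ for large $t$. By Sard's theorem, $|\Xi|^2$ attains a positive regular value. After a dilation of $f$ we may assume that it does so for the first time at $t=1$. Then $b(1)\neq0$, and $\Xi(t)\neq\Xi(1)$ for $0\leqslant t<1$. Put $\gamma=\Xi-\Xi(1)$ and $\tau=1-t$. There is $\kappa_0>0$ such that, on $[0,1]$,
\begin{equation}\label{gamma}
\gamma'=b,\qquad|\gamma|\geqslant2\kappa_0\tau,\qquad\gamma+\tau b=O(\tau^2).
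\end{equation}

Fix a smooth real function $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=\pi/2$ on $[2,\infty)$. Let $0<\kappa\leqslant\kappa_0$. For small $\ep>0$ and $z\in\CC$ with $|z|\leqslant\kappa$, define
\begin{gather*}
g^0(r)=\ep\Bigl(\gamma(0)+z+\int_0^rsf(s)\,ds\Bigr),\\
u_0(x)=\Bigl[\frac{g^0(r)}r\cos\theta(\ep r)+\sin\theta(\ep r):\frac xr\cos\theta(\ep r)\Bigr].
\end{gather*}
This map is smooth and equivariant. It equals $[g^0:x]$ for $r\leqslant1/\ep$ and $y_0$ for $r\geqslant2/\ep$.

Let $k\geqslant4d^2+2$ be an integer. We use the weights
\begin{gather*}
\lambda=\ep\tau,\quad\sigma=\sqrt\tau,\quad m=\min(r,\sigma),\quad\omega=\frac\lambda{m+\lambda},\\
a=\frac{2d-5}{4k},\quad\delta=\frac a2,\quad\Lambda=\frac1\tau\Bigl(\frac\sigma m\Bigr)^a,\quad M=\ep\tau^{\delta-k}\sigma^{d/2-1}.
\end{gather*}
Thus $\lambda$ is the scale of concentration, $\sigma$ is the self-similar scale, and $\Lambda$ is the cost we allow for one time derivative. Note that $a\leqslant1/4$, and that $\omega$ is comparable to $\ep\sigma$ for $r\geqslant\sigma$. Also
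\begin{equation}\label{weights}
\tau\Lambda\geqslant1,\qquad m\omega/\tau\leqslant\ep,\qquad\omega/\tau\leqslant\ep^a\tau^\delta\Lambda,
\end{equation}
where the last inequality follows from $\omega\leqslant(\lambda/m)^a$.

Put $\zeta(t)=g(\lambda(t),t)/\ep$, so that $\zeta(0)=\gamma(0)+z$. Let $\delta_0=0$ and $\delta_j=\delta$ for $j\geqslant1$. On an interval $[0,t_1]$ with $t_1<\min(1,T_{\max})$ we consider the hypotheses
\begin{gather}
|\zeta-\gamma|\leqslant\kappa\tau,\label{H1}\\
\|V_k\|+\|q_k/m\|\leqslant KM,\label{H2}\\
|V_j|+|q_j|/m\leqslant K\tau^{\delta_j-1}\omega\Lambda^j\qquad(0\leqslant j\leqslant k-1).\label{H3}
\end{gather}

\begin{proposition}\label{boot}
There are $\kappa$, $k$, $K$ such that the following holds for all small $\ep$ and all $|z|\leqslant\kappa$. Conditions \eqref{H2} and \eqref{H3} hold at $t=0$. If \eqref{H1}--\eqref{H3} hold on $[0,t_1]$, then \eqref{H2} and \eqref{H3} hold there with $K/2$ in place of $K$, and $|\zeta'-b|\leqslant\kappa/2$.
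\end{proposition}

The proof occupies this section and the next two, where \eqref{H1}--\eqref{H3} are assumed. The dependence of constants matters:
\begin{itemize}
\item $C_*$ denotes constants depending only on $d$ and $f$;
\item constants in $\lesssim$ may also depend on $k$ and $\theta$, but not on $K$;
\item constants in $\lesssim_K$, and those written $C_K$, may depend on $K$ too;
\item $o(1)$ tends to $0$ with $\ep$ for fixed $k,K$, uniformly in $z$, $t_1$, $t$ and $r$.
\end{itemize}
We always take $\ep$ small after $k$ and $K$ are fixed.

Where $q$ vanishes on an open set at $t=0$, the data agree with a stationary solution. So $V_j(0)$ and $q_j(0)$ are supported in $\operatorname{supp}f\cup\{1\leqslant\ep r\leqslant2\}$. On the first set they are $O(\ep)$, since $w$ and its derivatives are $O(\ep)$ and $w=0$ is stationary. On the second they are $O(\ep^{2j+1})$ by scaling. Hence at $t=0$, for $j\leqslant k$,
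\begin{equation}\label{init}
|V_j|+|q_j|\lesssim\ep,\qquad\|V_j\|+\|q_j\|\lesssim\begin{cases}\ep&(j\geqslant d),\\ \ep^{-d}&(j<d).\end{cases}
\end{equation}
In particular \eqref{H2} and \eqref{H3} hold at $t=0$ if $K$ is large. Integrating \eqref{H2} repeatedly in time, we get
\begin{equation}\label{lower}
\begin{aligned}
\|V_j\|+\sigma^{-1}\|q_j\|&\lesssim_K\tau^{k-j}M&&(d\leqslant j\leqslant k),\\
\tau^{j+1}\|V_j\|&\lesssim_K\ep^{-d}&&(j<d).
\end{aligned}
\end{equation}

Let $h^0=(|\ep\zeta|^2-r^2)/(|\ep\zeta|^2+r^2)$.

\begin{lemma}\label{shape}
For $0<r\leqslant1/(C_K\ep)$ we have
\begin{equation}\label{gshape}
|g-\ep\zeta|\lesssim_K\ep(r+\lambda)^2 .
\end{equation}
For all $r$ we have $|X|/r\lesssim_K\omega/m$. For $r\leqslant\sigma$ we have $h-h^0=o(1)$ and $1+h\lesssim_K\omega^2$. Moreover
\begin{equation}\label{kernel}
e^{H(s,r)}\leqslant
\begin{cases}C_*\,\omega(r)/\omega(s)&(r\leqslant s\leqslant\sigma),\\ C_*&(r\leqslant s\leqslant\lambda\ \text{ or }\ \lambda\leqslant s\leqslant r\leqslant\sigma).\end{cases}
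\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{shape}]
By \eqref{gamma} and \eqref{H1}, $\kappa_0\lambda\leqslant|\ep\zeta|\leqslant C_*\lambda$. By \eqref{chart} and \eqref{H3},
$$|g_r|=|q|\,\frac{r^2+|g|^2}r\leqslant K\ep\,\frac{r^2+|g|^2}{r+\lambda}.$$
So $|g_r|\lesssim_K\ep(r+\lambda)$ as long as $|g-\ep\zeta|\leqslant r+\lambda$. Integrating from $r=\lambda$ gives \eqref{gshape}. The bounds on $X$ and $h$ follow from \eqref{chart}, together with $|X|\leqslant1$ for $r\geqslant1/(C_K\ep)$. In particular $h\geqslant0$ for $r\leqslant\lambda/C_*$ and $h\leqslant0$ for $C_*\lambda\leqslant r\leqslant\sigma$. Since $|h|\leqslant1$, this gives \eqref{kernel}.
\end{proof}

Split off the terms of highest order in $B_k$ by writing
\begin{equation}\label{Bk}
B_k=4V_k\overline X/r+4i\Imag(V_k\overline q+V\overline{q_k})+\widetilde B_k .
\end{equation}
Set $\widetilde B_l=B_l$ for $l\leqslant k-1$.

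\begin{lemma}\label{comm}
For $l\leqslant k$ and $1\leqslant j\leqslant k-1$,
\begin{equation}\label{commpt}
|\widetilde B_l|\lesssim_K\frac{\omega^2\Lambda^l}{\tau m},\qquad|P_j|+m|Q_j|=o(1)\,\tau^{\delta-1}\omega\Lambda^j .
\end{equation}
If $i\leqslant k-1$ and $k-2\leqslant l+i\leqslant k$, then
\begin{equation}\label{commL2}
\|\widetilde B_lq_i\|+\|m\widetilde B_lV_i\|=o(1)\,\tau^{k-l-i-1}M .
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{comm}]
By \eqref{sphere}, $\nabla_t^jX$ with $j\geqslant1$ is a sum of products of a bounded factor with $V_{i_1},\dots,V_{i_p}$, where $p\geqslant1$ and $\sum(i_\nu+1)=j$. So $|\nabla_t^jX|/r\lesssim_K\omega\Lambda^j/m$ for $0\leqslant j\leqslant k$. The bound on $\widetilde B_l$ now follows from \eqref{B}, \eqref{H3} and $m^2\leqslant\tau$. Consequently
\begin{equation}\label{prod}
|\widetilde B_lq_i|+m|\widetilde B_lV_i|\lesssim_K\tau^{-2}\omega^3\Lambda^{l+i}.
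\end{equation}
In $P_j$ and $Q_j$ we have $l+i=j-1$, so the last inequality in \eqref{weights} gives the second bound in \eqref{commpt}.

We prove \eqref{commL2} first on $r\leqslant\sigma$. Since $d-1-2ka=3/2$ and $\lambda/\sigma=\ep\sigma$,
\begin{align*}
\|\tau^{-2}\omega^3\Lambda^k\|_{L^2(r\leqslant\sigma)}&\leqslant\tau^{-k-2}\sigma^{ka}\Bigl(\int_0^\sigma\omega^6r^{3/2}dr\Bigr)^{1/2}\\
&\lesssim\tau^{-k-2}\sigma^{ka}\lambda^{5/4}=\tau^{-\delta}(\ep\sigma)^{1/4}\frac M\tau .
\end{align*}
As $\delta\leqslant1/8$ and $\Lambda^{l+i}\leqslant\tau^{k-l-i}\Lambda^k$, this and \eqref{prod} give the claim.

On $r\geqslant\sigma$, call $\tau^{j+1}|V_j|$ and $\sigma\tau^j|q_j|$ the factors of order $j$. Those with $j\leqslant k-1$, and also $\sigma|X|/r$, are bounded by $C_K\ep\sigma$. After multiplication by $\tau^{l+i+2}$, the left side of \eqref{prod} is bounded by a sum of products of at least three of these quantities. Each product contains some $V_j$. If a factor has order at least $d$, we estimate it by \eqref{lower}, and the product has norm at most $C_K(\ep\sigma)^2\tau^{k+1}M$. Otherwise each factor accounts for at most $d$ of the $l+i$ time derivatives, so there are at least $(k-2)/d\geqslant4d$ factors. Then \eqref{lower} bounds the norm by $C_K\ep^{-d}(\ep\sigma)^{4d-1}$. This is again at most $C_K(\ep\sigma)^2\tau^{k+1}M$, because $\tau^{k+1}M=\ep\sigma^{1+d/2+2\delta}$.
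\end{proof}

In particular,
\begin{equation}\label{PQ}
\|P_k\|+\|mQ_k\|+\tau^{-1}\|mQ_{k-1}\|=o(1)M .
\end{equation}

\section{Linear Approximation}\label{s4}
We now identify the speed of concentration. In the region of \eqref{gshape} put $Y=g_t/\ep$ and $Z=g_r/(\ep r)$, so that $Y_r=rZ_t$. Write $Y_\lambda(t)=Y(\lambda(t),t)$.

\begin{lemma}\label{linear}
We have $Y_\lambda-b=o(1)$ and $\zeta'-b=o(1)$. Moreover
\begin{equation}\label{modulus}
|Y_\lambda(t)-Y_\lambda(t')|\lesssim_K(1-t')^\delta\qquad(0\leqslant t'\leqslant t\leqslant t_1).
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{linear}]
Let $\lambda\leqslant r\leqslant\sigma$. Then $|w|\lesssim_K\omega$, so the Christoffel term in $\nabla_t$ has size $|w||w_t|\lesssim_K\omega^2/\tau\leqslant\tau^\delta\Lambda$. Thus \eqref{chart} and \eqref{H3} give
$$|Y|+|Z|\lesssim_K1,\qquad|Y_t|+|Z_t|\lesssim_K\tau^\delta\Lambda .$$
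Using $Y_r=rZ_t$, we deduce
\begin{equation}\label{Yr}
|Y(r,t)-Y_\lambda(t)|\lesssim_K\tau^\delta r/\sigma,\qquad\Bigl|\frac d{dt}Y(\sigma(t),t)\Bigr|\lesssim_K\tau^{\delta-1}.
\end{equation}
These two bounds imply \eqref{modulus}.

Next fix a compact subset of $\{r>0,\ 0\leqslant t<1\}$, and consider its part with $t\leqslant t_1$. There $w$ and $w_r$ are $O(\ep)$, and $Y,Z,Y_t,Z_t$ are bounded uniformly in $\ep$. The first equation in \eqref{sys} becomes
$$Y=i\bigl(rZ_r+(d-2)Z\bigr)+O(\ep^2).$$
Hence $Y$ and $Z$ are uniformly Lipschitz. Take any sequence $\ep\to0$, with arbitrary $z$ and $t_1$. Along a subsequence, $t_1$ converges and $Y,Z$ converge locally uniformly to $Y^\infty,Z^\infty$. The limits satisfy
$$Y^\infty=i\bigl(rZ^\infty_r+(d-2)Z^\infty\bigr),\quad Y^\infty_r=rZ^\infty_t,\quad|Z^\infty|\leqslant K,\quad Z^\infty|_{t=0}=f.$$
So $Z^\infty_t=i\Delta Z^\infty$ in $\RR^d\setminus\{0\}$. The origin is removable, since $Z^\infty$ is bounded and a cutoff at radius $\rho$ produces an error $O(\rho^{d-2})$. By uniqueness for tempered distributions, $Z^\infty=e^{it\Delta}f$. Therefore $Y^\infty$ does not depend on the sequence, is smooth, and satisfies $Y^\infty(0,t)=b(t)$.

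It follows that $Y-Y^\infty=o(1)$ on each compact subset as above. By the first bound in \eqref{Yr} with $r$ small, $Y_\lambda-b=o(1)$ for $t\leqslant\min(t_1,t')$, for each fixed $t'<1$. By \eqref{modulus} with $t'$ close to $1$, this holds on all of $[0,t_1]$. Finally $\zeta'=Y_\lambda-\ep\lambda Z(\lambda,t)$.
\end{proof}

The next lemma gives bounds whose main constants do not depend on $k$ or $K$. Put
$$\Theta=\frac{1-(h^0)^2}{\tau r}\geqslant0 .$$

\begin{lemma}\label{core}
For all $r>0$,
\begin{equation}\label{coreest}
|V|+\frac{|q|}r\leqslant\frac{C_*}\tau,\qquad|B-\Theta|\leqslant\frac{C_*(\kappa+\tau)+o(1)}{\tau r}+\frac{C_K\ep^2}m .
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{core}]
By \eqref{chart}, $V=\beta X$ at $r=\lambda$, where $\beta=-Y_\lambda/\zeta$. By \eqref{gamma}, \eqref{H1} and Lemma~\ref{linear},
$$|\tau\beta-1|=|\zeta+\tau Y_\lambda|/|\zeta|\leqslant C_*(\kappa+\tau)+o(1).$$
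By \eqref{sys}, $A(V-\beta X)=q_1-\beta hq$. Apply \eqref{ode2} with $r'=\lambda$, and use \eqref{kernel} and \eqref{H3}. For $r\leqslant\sigma$ we get
$$\tau|V-\beta X|\lesssim_K\tau\int_0^\sigma\ep\Lambda\,dr\lesssim\ep\sigma=o(1).$$
For $r\geqslant\sigma$, \eqref{H3} gives $\tau|V|=o(1)$. This proves the bound on $V$, and \eqref{ode1} then gives the bound on $q$.

For $r\leqslant\sigma$ we obtain $4V\overline X=\beta(1-h^2)+o(1)/\tau$, and we know that $h-h^0=o(1)$. The second term in \eqref{B} is at most $C_K\ep^2/m$. For $r\geqslant\sigma$, both $|B|$ and $\Theta$ are at most $C_K\ep^2/\sigma$. This proves the second inequality.
\end{proof}

\section{Geometric Energy Estimate}\label{s5}
We estimate the corrected energy
$$E=\tfrac12\|V_k\|^2-(Jq_k,Q_k).$$

\begin{lemma}\label{energy}
One can choose $\kappa$ and $k$, depending only on $d$ and $f$, so that $\|V_k\|\lesssim M$ on $[0,t_1]$.
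\end{lemma}
\begin{proof}[Proof of Lemma~\ref{energy}]
By \eqref{sysj} and the antisymmetry of $J$,
\begin{align*}
(V_{k+1},V_k)&=-(Jq_{k+1},AV_k)-(JP_{k+1},V_k)\\
&=(Jq_{k+1},Q_k)-(JP_{k+1},V_k).
\end{align*}
The remaining $q_{k+1}$ is removed by the correction in $E$. Thus
\begin{align*}
E'&=-(Jq_k,\nabla_tQ_k)-(JP_{k+1},V_k)=\mathrm{I}+\mathrm{II}+\mathrm{III},\\
\mathrm{I}&=-(2k+1)(Jq_k,BV_k),\\
\mathrm{II}&=-(Jq_k,B_kV)-(Jq,B_kV_k).
\end{align*}
Here $\mathrm{III}$ is a linear combination of $(Jq_k,B_lV_{k-l})$ and $(Jq_{k-l},B_lV_k)$ with $1\leqslant l\leqslant k-1$. By \eqref{H2} and \eqref{commL2},
$$\mathrm{III}=o(1)M^2/\tau .$$
By \eqref{hardy}, \eqref{sysj} and \eqref{PQ},
\begin{equation}\label{equiv}
\|q_k/r\|\leqslant C_*\|V_k\|+o(1)M,\qquad\|V_k\|^2=2E+o(1)M^2 .
\end{equation}

In $\mathrm{II}$ we insert \eqref{Bk}. By \eqref{commL2}, $\widetilde B_k$ contributes $o(1)M^2/\tau$. Since $m|V|+|q|\lesssim_K\ep$, the middle term of \eqref{Bk} contributes at most $C_K\ep^2M^2$. By \eqref{coreest}, the first term contributes at most $C_*\tau^{-1}(\|q_k/r\|+\|V_k\|)\|V_k\|$. Hence
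$$\mathrm{II}\leqslant C_*\|V_k\|^2/\tau+o(1)M^2/\tau .$$

In $\mathrm{I}$ we replace $B$ by $\Theta$. By \eqref{coreest} and \eqref{equiv}, the error is at most
$$C_*k(\kappa+\tau)\|V_k\|^2/\tau+o(1)M^2/\tau .$$
By \eqref{sysj} and \eqref{PQ},
$$-(Jq_k,\Theta V_k)=(q_k,\Theta A^*q_k)+o(1)M^2/\tau .$$
Since $r\p_rh^0=-(1-(h^0)^2)$, we have $r\Theta_r=(2h^0-1)\Theta$. Integration by parts therefore gives
\begin{align*}
(q_k,\Theta A^*q_k)&=\int_0^\infty\Bigl(\frac{\Theta_r}2+\frac{d-1}{2r}\Theta-\frac{d-1+h}r\Theta\Bigr)|q_k|^2r^{d-1}dr\\
&=\int_0^\infty\Bigl(h^0-h-\frac d2\Bigr)\frac\Theta r|q_k|^2r^{d-1}dr .
\end{align*}
On $r\leqslant\sigma$ the integrand is nonpositive, by Lemma~\ref{shape}. On $r\geqslant\sigma$ we have $\Theta/r\lesssim\ep^2/m^2$, so that part is at most $C_K\ep^2M^2$.

Collecting the estimates and using \eqref{equiv}, we find $C_0\geqslant1$, depending only on $d$ and $f$, such that
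$$E'\leqslant C_0(1+k\kappa+k\tau)\frac E\tau+o(1)\frac{M^2}\tau .$$
Fix $\kappa=\min(\kappa_0,1/(4C_0))$ and $k\geqslant\max(4C_0,4d^2+2)$. Then $C_0(1+k\kappa)\leqslant k/2$. On the other hand, $(M^2)'\geqslant kM^2/\tau$. So, whenever $y=E/M^2$ is at least $1$,
$$y'\leqslant-\frac{k}{2\tau}y+C_0ky+\frac{o(1)}\tau\leqslant C_0ky .$$
By \eqref{init}, $y(0)\lesssim1$. Hence $y\lesssim1$, and the lemma follows from \eqref{equiv}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{boot}]
Take $\kappa$ and $k$ from Lemma~\ref{energy}. The bound on $\zeta'-b$ is contained in Lemma~\ref{linear}. We show that \eqref{H2} and \eqref{H3} hold with a constant independent of $K$. Choosing $K$ large and then $\ep$ small completes the proof.

\smallskip\noindent\textbf{Step 1: order $k$.}
By Lemma~\ref{energy}, \eqref{sysj} and \eqref{PQ}, $\|A^*q_k\|\lesssim M$. Integration in time gives $\|V_{k-1}\|\lesssim\tau M$. Hence
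$$\|q_k\|^2=(A^*q_k,V_{k-1})+(q_k,Q_{k-1})\lesssim\tau M^2 .$$
Together with \eqref{hardy}, this yields $\|V_k\|+\|q_k/m\|\lesssim M$ and $|q_k|\lesssim Mr^{1-d/2}$. Since $ka=d/2-5/4$, the last bound implies
\begin{equation}\label{weak}
|q_{j+1}|\lesssim\ep\tau^\delta\Lambda^{j+1}(\sigma/m)^{1/4}
\end{equation}
for $j=k-1$. For $j\leqslant k-2$, \eqref{weak} follows from the improved \eqref{H3} of order $j+1$.

\smallskip\noindent\textbf{Step 2: orders $j=k-1,\dots,1$.}
We argue by downward induction, so \eqref{weak} is available. For $r\geqslant\sigma$ we need
\begin{equation}\label{outer}
\sigma|V_j|+|q_j|\lesssim\ep\tau^{\delta-j}.
\end{equation}
Let $j=k-1$. The bound on $q_j$ follows by integrating $|q_k|\lesssim Mr^{1-d/2}$ in time. For $V_j$ we average \eqref{ode2} over $r'\in[r,r+\sigma]$, where the exponentials are at most $2$. By \eqref{weak} and \eqref{commpt},
$$|V_{k-1}(r)|\lesssim\sigma^{-d/2}\|V_{k-1}\|+\sigma\sup_{s\geqslant\sigma}|q_k-Q_{k-1}|\lesssim\ep\sigma\tau^{\delta-k}.$$
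Let $j\leqslant k-2$. At an earlier time $1-\tau'$ and at the same radius $r\geqslant\sigma=\sqrt\tau$, the induction hypothesis gives
$$\sigma|V_{j+1}|+|q_{j+1}|\lesssim\ep\tau'^{\,\delta-j-1}(\tau'/\tau)^{(j+1)a/2}.$$
Since $\delta+(j+1)a/2<j$, integration over $\tau'\in[\tau,1]$ and \eqref{init} give \eqref{outer}.

Now let $r\leqslant\sigma$. By \eqref{ode2} with $r'=\sigma$ and \eqref{kernel},
\begin{equation}\label{inward}
\frac{|V_j(r)|}{\omega(r)}\lesssim\frac{|V_j(\sigma)|}{\omega(\sigma)}+\int_r^\sigma\frac{|q_{j+1}|}\omega\,ds+\int_r^\sigma\frac{|Q_j|}\omega\,ds .
\end{equation}
Each term on the right is $\lesssim\tau^{\delta-1}\Lambda(r)^j$. For the first this is \eqref{outer}. For the second use \eqref{weak}, $\ep/\omega\lesssim\sigma/\tau$ and $\int_0^\sigma(\sigma/s)^{a+1/4}ds\lesssim\sigma$. For the third use \eqref{commpt} and $\int_r^\sigma\Lambda^js^{-1}ds\lesssim\Lambda(r)^j$. Next we apply \eqref{ode1} and \eqref{commpt}. Since $s\omega(s)$ is increasing and $ja<d-2$,
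\begin{equation}\label{outward}
|q_j(r)|\leqslant r^{2-d}\int_0^rs^{d-2}(|V_j|+|P_j|)\,ds\lesssim\tau^{\delta-1}r\omega\Lambda^j .
\end{equation}
This proves \eqref{H3} of order $j$ with a constant independent of $K$.

\smallskip\noindent\textbf{Step 3: order $0$.}
By \eqref{sys}, $\nabla_r(rV)=rq_1+(1+h)V$. Along the curve $r=\sigma(t)$ we therefore have, by Step 2 and Lemma~\ref{shape},
$$\Bigl|\frac d{dt}\bigl|\sigma V(\sigma,t)\bigr|\Bigr|\leqslant\sigma|V_1|+|q_1|+\frac{(1+h)|V|}\sigma\lesssim\ep\tau^{\delta-1}+C_K\ep^3 .$$
So $|V(\sigma,t)|\lesssim\ep/\sigma$. As $P_0=Q_0=0$, \eqref{inward} and \eqref{outward} give $|V|+|q|/r\lesssim\omega/\tau$ for $r\leqslant\sigma$. For $r\geqslant\sigma$ we integrate \eqref{outer} with $j=1$ in time. We start from the time at which $\sigma$ was equal to $r$, or from $t=0$ if $r\geqslant1$. This gives $\sigma|V|+|q|\lesssim\ep$, which is \eqref{H3} of order $0$.
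\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{profile}}\label{s6}
\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\kappa,k,K,\ep$ as in Proposition~\ref{boot}. From now on constants may depend on all of them. For $|z|\leqslant\kappa$, let $t_*(z)$ be the supremum of the times $t_1<\min(1,T_{\max})$ such that \eqref{H1} holds on $[0,t_1]$. By Proposition~\ref{boot} and continuity in time, \eqref{H2} and \eqref{H3} hold on $[0,t_*)$.

By \eqref{density}, $|\nabla u|\leqslant C|q|+C(r^2+|g|^2)^{-1/2}$ and $|\nabla u|\geqslant(r^2+|g|^2)^{-1/2}$. So \eqref{H3} and Lemma~\ref{shape} give, on $[0,t_*)$,
\begin{equation}\label{grad}
|\nabla u(t,x)|\leqslant C+\frac C{|x|+\lambda},\qquad|\nabla u(t,\lambda e_1)|\geqslant\frac1{C\lambda}.
\end{equation}

Suppose that $t_*(z)<1$ for every $z$. By \eqref{grad} and Lemma~\ref{local}, $t_*<T_{\max}$. Hence $|\zeta-\gamma|=\kappa\tau$ at $t_*$. At any time up to $t_*$ at which this equality holds, Proposition~\ref{boot} gives
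$$\frac d{dt}\bigl(|\zeta-\gamma|-\kappa\tau\bigr)\geqslant\kappa-|\zeta'-b|\geqslant\frac\kappa2 .$$
Thus $t_*$ is the first time of equality, and the exit is transversal. By Lemma~\ref{local}, $t_*$ is continuous in $z$, and so is the map
$$z\mapsto\frac{\zeta(t_*)-\gamma(t_*)}{1-t_*}.$$
It sends the disc $|z|\leqslant\kappa$ into its boundary. On the boundary $t_*=0$, so there it is the identity. This contradicts Brouwer's theorem.

Therefore $t_*(z)=1$ for some $z$. For this $z$, \eqref{grad} shows that $T_{\max}=1$ and that $\|\nabla u(t)\|_{L^\infty}$ is comparable to $(1-t)^{-1}$. Finally, replace $u$ by $u(t/\rho^2,x/\rho)$. This multiplies the energy by $\rho^{d-2}$, and the new data are constant for $|x|\geqslant2\rho/\ep$. A small $\rho$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{profile}]
It suffices to consider the solution before rescaling. The gradient bound is contained in \eqref{grad}. By \eqref{modulus}, $\zeta'=Y_\lambda+O(\lambda)$ has a limit as $t\uparrow1$, and $\zeta\to0$ by \eqref{H1}. So $\zeta/\tau$ converges to some $\zeta_*$, and $|\zeta_*|\geqslant\kappa_0$. By \eqref{gshape},
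$$u(t,\tau x)=\bigl[g(\tau|x|,t)/\tau:x\bigr]\longrightarrow[\ep\zeta_*:x]$$
locally uniformly in $x$. This is the assertion with $\mu=1/(\ep\zeta_*)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BIKT} I.~Bejenaru, A.~D.~Ionescu, C.~E.~Kenig and D.~Tataru, \emph{Global Schr\"odinger maps in dimensions $d\geqslant2$: small data in the critical Sobolev spaces}, Ann. of Math. \textbf{173} (2011), 1443--1506.
\bibitem{CMM} R.~C\^ote, Y.~Martel and F.~Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. \textbf{27} (2011), 273--302.
\bibitem{Ding} W.~Ding, \emph{On the Schr\"odinger flows}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 283--291.
\bibitem{DTZ} W.~Ding, H.~Tang and C.~Zeng, \emph{Self-similar solutions of Schr\"odinger flows}, Calc. Var. Partial Differential Equations \textbf{34} (2009), 267--277.
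\bibitem{DW} W.~Ding and Y.~Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A \textbf{44} (2001), 1446--1464.
\bibitem{GSZ} P.~Germain, J.~Shatah and C.~Zeng, \emph{Self-similar solutions for the Schr\"odinger map equation}, Math. Z. \textbf{264} (2010), 697--707.
\bibitem{GKT} S.~Gustafson, K.~Kang and T.-P.~Tsai, \emph{Schr\"odinger flow near harmonic maps}, Comm. Pure Appl. Math. \textbf{60} (2007), 463--499.
\bibitem{HV} M.~A.~Herrero and J.~J.~L.~Vel\'azquez, \emph{Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques}, C. R. Acad. Sci. Paris S\'er. I \textbf{319} (1994), 141--145.
\bibitem{JXYZ} J.~Jendrej, J.~Xu, X.~Yuan and L.~Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.
\bibitem{Li} Z.~Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: high dimensions}, J. Funct. Anal. \textbf{281} (2021).
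\bibitem{Mc} H.~McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations \textbf{32} (2007), 375--400.
\bibitem{MRR} F.~Merle, P.~Rapha\"el and I.~Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. \textbf{193} (2013), 249--365.
\bibitem{MRR2} F.~Merle, P.~Rapha\"el and I.~Rodnianski, \emph{Type II blow up for the energy supercritical NLS}, Camb. J. Math. \textbf{3} (2015), 439--617.
\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.
\bibitem{O} E.~Onodera, \emph{A third-order dispersive flow for closed curves into K\"ahler manifolds}, J. Geom. Anal. \textbf{18} (2008), 889--918.
\bibitem{P} G.~Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. \textbf{330} (2014), 69--105.
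\bibitem{RR} P.~Rapha\"el and I.~Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 1--122.
\bibitem{RRS} I.~Rodnianski, Y.~A.~Rubinstein and G.~Staffilani, \emph{On the global well-posedness of the one-dimensional Schr\"odinger map flow}, Anal. PDE \textbf{2} (2009), 187--209.
\bibitem{RS} I.~Rodnianski and J.~Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. \textbf{172} (2010), 187--242.
\bibitem{SSB} P.-L.~Sulem, C.~Sulem and C.~Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. \textbf{107} (1986), 431--454.
\bibitem{TZ} L.~Tu and Y.~Zhou, \emph{Low-regularity Schr\"odinger map flow on high-dimensional periodic domains}, arXiv:2606.12926.
\bibitem{WZ} S.~Wang and Y.~Zhou, \emph{Periodic Schr\"odinger map flow on K\"ahler manifolds}, arXiv:2302.09969.
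\end{thebibliography}
\end{document}
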